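\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Ds}{(-\Delta)^s}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The stochastic KPZ equation with fractional diffusion]{On the stochastic KPZ equation with fractional diffusion: Gaussian fluctuations at every coupling strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large scale behavior of the solution to the problem
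$$
(P)\ \left\{
\begin{array}{rcll}
u_t+\Ds u&=&\frac\lambda2|\n u|^2+f&\text{ in }(0,\infty)\times\R^N,\\
u(0,x)&=&0&\text{ in }\R^N,
\end{array}\right.
$$
where $f$ is a Gaussian noise, white in time, smooth and of finite range in space. For $\frac12<s<\frac34$, in every dimension and with no smallness assumption on $\lambda$ or $f$, the rescaled fluctuations of $u$ converge to the solution of the fractional Edwards--Wilkinson equation with an effective noise strength. Thus there is no strong coupling phase in this range. If $N=1$, the variance of the height divided by $t^{1-\frac1{2s}}$ converges. If $N\ge2$, the variance stays bounded. For $\frac34\le s<1$ we prove that the height fluctuations are at most of order $t^{\frac13+\e}$.
\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Kardar, Parisi and Zhang \cite{KPZ} proposed the equation
$$u_t-\Delta u=\tfrac\lambda2|\n u|^2+f,$$
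with a random source $f$, for the height of a growing interface. Its importance comes from what happens at large scales. When $\lambda=0$ one has the Edwards--Wilkinson equation and the fluctuations are Gaussian. When $\lambda\ne0$ and $N=1$ they are of order $t^{1/3}$ and belong to a different universality class. A non Gaussian, or \emph{strong coupling}, phase is also expected for $N=2$, and for $N\ge3$ if $|\lambda|$ is large.

Mann and Woyczy\'nski \cite{MW} replaced the Laplacian by a fractional Laplacian in order to model surface transport by L\'evy flights. This raises the question of the universality class of the new equation, which is the subject of the present paper. We consider
\begin{equation}\label{P}
\left\{
\begin{array}{rcll}
u_t+\Ds u&=&\frac\lambda2|\n u|^2+f&\text{ in }(0,\infty)\times\R^N,\\
u(0,x)&=&0&\text{ in }\R^N.
\end{array}\right.
\end{equation}
Here $N\ge1$, $\frac12<s<1$, $\lambda\ne0$, and $\Ds$ is the Fourier multiplier $|k|^{2s}$. The source is
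$$f=\p_tW,\qquad W(t,x)=\int_0^t\int_{\R^N}\phi(x-y)\,\xi(dr\,dy),$$
where $\xi$ is a space--time white noise and $\phi\in C_c^\infty(\R^N)$ is arbitrary. Problem \eqref{P} has a unique solution, see Definition \ref{def} and Proposition \ref{whole}.

The deterministic equation has been studied in $\R^N$ by Karch and Woyczy\'nski \cite{KW}. Abdellaoui, Peral, Primo and Soria \cite{APPS} treat bounded domains and general powers of the gradient. They obtain existence and non existence results from gradient estimates for the heat kernel, and comparison results from a linear problem with drift. Their work is our starting point. It is motivated by KPZ universality but leaves the random source aside.

For the random problem there are non rigorous predictions by Katzav \cite{Ka}, based on a self-consistent expansion. He finds a phase with the exponents of the linear equation when $N>6s-4$. For $N=1$ he finds the usual KPZ phase only when $s>\frac34$. He also lists a further strong coupling phase, with roughness exponent $2-2s$, as possible whenever $s>\frac12$ and $N>6s-4$.

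The closest rigorous results are of two kinds. For $s=1$, Edwards--Wilkinson limits are known when $N\ge3$ and the coupling is below a threshold \cite{MU,DGRZ,CNN}, and when $N=2$ and the coupling tends to zero with the scale \cite{CSZ}. These proofs use the Hopf--Cole transformation. Gaussian limits are also known for stochastic Burgers equations \cite{CGT} and for particle systems with long jumps \cite{GJ,Se}, which are built so as to have an explicit invariant measure. For \eqref{P} there is no Hopf--Cole transformation and no explicit invariant measure is known. To our knowledge no scaling limit had been obtained for it, even for small $\lambda$.

Our main result needs no small parameter. For $R\ge1$ put
$$U_R(t,x)=R^{\frac{N-2s}2}\big(u(R^{2s}t,Rx)-\E u(R^{2s}t,Rx)\big).$$

\begin{Theorem}\label{main}
Assume that $\frac12<s<\frac34$. For every $N$, $\lambda$ and $\phi$ there is a finite constant $\sigma\ge|\int\phi|$ with the following property. Let $U$ be the solution to
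\begin{equation}\label{EW}
U_t+\Ds U=\sigma\,\xi,\qquad U(0)=0.
\end{equation}
Then, for all $t_1,\dots,t_I>0$ and $\varphi_1,\dots,\varphi_I\in C_c^\infty(\R^N)$,
$$\big(\langle U_R(t_i),\varphi_i\rangle\big)_{i\le I}\longrightarrow\big(\langle U(t_i),\varphi_i\rangle\big)_{i\le I}\quad\text{in law as }R\to\infty.$$
The covariances converge with an error $O(R^{-c})$ for some $c>0$.
\end{Theorem}

For the height at a single point the behavior depends on the dimension.

\begin{Theorem}\label{height}
Assume that $\frac12<s<\frac34$, and let $\lambda$ and $\phi$ be arbitrary.
\begin{enumerate}
\item[(I)] If $N=1$, Theorem \ref{main} also holds with Dirac masses in place of the $\varphi_i$. In particular $u(t,x)$ is asymptotically Gaussian, and
$$\operatorname{Var}u(t,x)=\Big(\frac{\sigma^2\,\Gamma(\frac1{2s})}{2^{\frac1{2s}}\pi(2s-1)}+O(t^{-c})\Big)\,t^{1-\frac1{2s}}\quad\text{as }t\to\infty.$$
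\item[(II)] If $N\ge2$, then $\sup_{t,x}\E|u(t,x)-\E u(t,x)|^q<\infty$ for all $1\le q<\infty$.
\end{enumerate}
\end{Theorem}

Hence for $s<\frac34$ problem \eqref{P} has a single phase, and the additional phase listed in \cite{Ka} does not occur. In the physical dimension $N=2$ the surface does not roughen, however strong the noise is.

The threshold $\frac34$ has a simple explanation. If the height varies by $R^\chi$ over a distance $R$, the ratio of the nonlinear term to the diffusion at that scale is $R^{\chi+2s-2}$. The next a priori estimate says that $\chi\le\frac12$ in all cases.

\begin{Theorem}\label{apriori}
Assume that $\frac12<s<1$. For all $1\le q<\infty$ and $\e>0$ there is $C$ such that, for $t\ge1$ and $|x-x'|\ge1$,
$$\|u(t,x)-u(t,x')\|_q\le Ct^\e|x-x'|^{\frac12},\qquad\|u(t,x)-\E u(t,x)\|_q\le Ct^{\max\{\frac13,\frac1{4s}\}+\e},$$
where $\|\cdot\|_q$ is the norm of $L^q(\mathbb P)$.
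\end{Theorem}

For $N=1$ and $s>\frac34$ these are the exponents of the KPZ phase predicted in \cite{Ka}. So the range of Theorem \ref{main} is expected to be optimal in dimension one, except perhaps for the endpoint. We do not prove this optimality.

Let us describe the proofs and the origin of the ideas. The bound on the increments starts from a Gaussian integration by parts. It produces an antisymmetric expression in two paths, which stops contributing once the paths become exchangeable. This mechanism is due to Gu and Quastel \cite{GQ}, who used it with directed polymers to reprove the invariance of Brownian motion for the classical equation in dimension one. We show that the jumps of the stable process make it quantitative in any dimension, without a polymer representation.

Next we bound the displacement caused by the drift $\n u$. We compare $u$ with tilted solutions, as is customary in the study of KPZ exponents (see for instance \cite{BQS}), and use a martingale recursion in the spirit of \cite{PU}. For $s<\frac34$ this displacement is smaller by a power than that of the stable process, although $\n u$ itself is not small. We deduce heat kernel bounds for the linearized equation, and a large scale Lipschitz estimate of the type known in homogenization \cite{AL}. They allow us to approximate $u$ by a sum of independent fields.

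Section \ref{s2} contains the notation and the basic tools. In Section \ref{s3} we estimate the gradient and the increments, and construct the solution. Section \ref{s4} deals with the drift and proves Theorem \ref{apriori}. The linearized equation is studied in Section \ref{s5}, and Theorems \ref{main} and \ref{height} are proved in Section \ref{s6}.

\section{Preliminaries and functional setting}\label{s2}

We write $a=2s\in(1,2)$. Replacing $u$ by $\lambda\varrho^{a-2}u(\varrho^at,\varrho x)$ with $\varrho$ large, we may assume that
$$\lambda=1,\qquad\operatorname{supp}\phi\subset B_1.$$
This multiplies $\sigma$ and $|\int\phi|$ by the same factor. The letters $C,c$ denote positive constants, which may depend on $N,s,\phi$ and on exponents that have been fixed. We put $\phi_y=\phi(\cdot-y)$ and $\omega(g,R)=\sup_{|x-x'|\le R}|g(x)-g(x')|$.

\begin{Definition}\label{def}
A random function $u$ is a solution to \eqref{P} if the following holds almost surely. For all $T>0$ and $\beta<1$ we have $u\in C([0,T];C^{1,\beta}_{loc}(\R^N))$, the function $(|u|+|\n u|)(1+|x|)^{-1/2}$ is bounded on $[0,T]\times\R^N$, and \eqref{P} holds at every point after integration in time.
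\end{Definition}

The difference of two solutions solves $w_t+\Ds w=b\cdot\n w$ with $|b|\le C(1+|x|)$. Comparison with $\pm\e e^{C't}(1+|x|^2)^{1/2}$ gives $w=0$. So the solution is unique, and its law is invariant under translations in $x$.

\subsection{The periodic problem}
Most of the work is done on the torus $\T_L=\R^N/L\mathbb Z^N$, where $L$ is a large power of $2$, up to the time
$$T=T_L=\lfloor L^{1/4}\rfloor.$$
The noise is the periodic extension of the restriction of $\xi$ to $[-\frac L2,\frac L2)^N$. Constants never depend on $L$.

Let $P_t=e^{-t\Ds}$, with kernel $p_t$. In $\R^N$ one has (see \cite{BJ}; the last bound follows from the second by scaling)
\begin{equation}\label{ker}
p_t(x)\asymp\frac t{(t^{1/a}+|x|)^{N+a}},\qquad|\n p_t(x)|\le\frac{Cp_t(x)}{t^{1/a}+|x|},\qquad|\p_tp_t|\le\frac Ct\,p_t.
\end{equation}
By summation over the periods, \eqref{ker} holds on $\T_L$ for $t\le L^a$, with $|x|$ the distance to $0$. In particular,
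\begin{equation}\label{shift}
|p_t(x+z)-p_t(x)|\le C|z|\,t^{-1/a}p_t(x)\quad\text{if }|z|\le2t^{1/a}.
\end{equation}

We use a form of the stochastic domination notation of \cite{EKY}. Let $X$ be a random variable and $\Phi>0$ a number, both depending on $L$ and on other parameters. We write
$$X\prec\Phi\quad\text{if}\quad\|X\|_q\le C_{q,\e}L^\e\Phi\ \text{ for all }q<\infty\text{ and }\e>0,$$
uniformly in the parameters. Such bounds can be added and multiplied. They imply $\mathbb P(|X|>L^\e\Phi)=O(L^{-A})$ for every $A$. The maximum of at most $L^C$ variables which are uniformly $\prec1$ is again $\prec1$. For instance, Kolmogorov's criterion on unit cubes gives
$$K:=1+\sup_{0\le r<t\le T,\ t-r\le1}(t-r)^{-\frac13}\|W(t)-W(r)\|_{C^4(\T_L)}\prec1.$$

For an integer $0\le n<T$, let $u^n$ be the solution of the equation in $[n,T]\times\T_L$ with $u^n(n)=0$. We set
$$G=1+\max_n\sup_{t,x}|\n u^n(t,x)|.$$

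\begin{Lemma}\label{crude}
The solution $u=u^n$ exists, is unique, and belongs to $C([n,T];C^k(\T_L))$ for all $k$. For every unit vector $e$ and for $0\le t-r\le1$,
\begin{equation}\label{semi}
\p_{ee}u\ge-C(K+\sqrt{KG}),\qquad G\le CL^2K,
\end{equation}
\begin{equation}\label{time}
|u(t,x)-u(r,x)|\le C(G^2+K)(t-r)^{\frac13}.
\end{equation}
\end{Lemma}

\begin{proof}
On $[r,r+1]$ put $\tilde W=W-W(r)$ and $v=u-\tilde W$. The equation becomes
\begin{equation}\label{v}
v_t+\Ds v=\tfrac12|\n v+\n\tilde W|^2-\Ds\tilde W.
\end{equation}
We have $\|\n P_tg\|_\infty\le Ct^{-1/a}\|g\|_\infty$ and $\frac1a<1$. Hence a contraction argument in Duhamel's formula gives a unique local solution with values in $C^k$, for each $k\ge1$, depending continuously on $W$. It persists as long as $\n u$ is bounded, by the singular Gronwall lemma and the bound $\||\n u|^2\|_{C^{k-1}}\le C\|\n u\|_\infty\|u\|_{C^k}$.

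Take $G$ over a compact interval of existence. The function $z=\p_{ee}v$ satisfies
$$z_t+\Ds z-\n u\cdot\n z=|\n\p_eu|^2+\n u\cdot\n\p_{ee}\tilde W-\Ds\p_{ee}\tilde W\ge\tfrac12(z^2-A^2)$$
with $A=C(K+\sqrt{KG})$. For $t\le n+1$ we take $r=n$ and compare $z$ with $-A$. For later times we compare it with $-A-\frac2{t-r}$ on an interval of length one. This proves the first bound in \eqref{semi}. By periodicity it implies $G\le CL(K+\sqrt{KG})$. This gives the second bound, and with it global existence. Finally, \eqref{time} follows from Duhamel's formula for \eqref{v}.
\end{proof}

\subsection{The linear problem with drift}
Let $Q^n_{t,r}$, $n\le r\le t\le T$, be the solution operator from time $r$ to time $t$ of
\begin{equation}\label{lin}
w_t+\Ds w=\n u^n\cdot\n w.
\end{equation}
Let $S$ be the stable process with generator $-\Ds$, defined on a separate probability space with expectation $\bE$. Its L\'evy density is $c|z|^{-N-a}$. Since $a>1$, we have $\bE S_\tau=0$ and $\bE\sup_{\rho\le\tau}|S_\rho|\le C\tau^{1/a}$. Also $\bP(\sup_{\rho\le\tau}|S_\rho|\ge R)\le C\tau R^{-a}$.

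For a fixed realization of the noise and $0\le\tau\le t-n$, define
$$X_\tau=x+S_\tau+Y_\tau,\qquad Y_\tau=\int_0^\tau\n u^n(t-\rho,X_\rho)\,d\rho.$$
We indicate these data by writing $\bE^n_{t,x}$. Dynkin's formula gives $Q^n_{t,r}g(x)=\bE^n_{t,x}g(X_{t-r})$.

Let $u'$ be another solution on $[r,t]$, with bounded first and second space derivatives. Suppose that its source coincides with that of $u^n$ in an open set $\mathcal O\subset\R^N$. There $w=u^n-u'$ satisfies $w_t+\Ds w-\n u^n\cdot\n w=-\frac12|\n w|^2$. Dynkin's formula, after a mollification in time, yields
\begin{equation}\label{comp}
(u^n-u')(t,x)\le\bE^n_{t,x}\big[(u^n-u')(t-\theta,X_\theta)\big]
\end{equation}
for every stopping time $\theta\le t-r$ not exceeding the exit time from $\mathcal O$.

\begin{Lemma}\label{small}
Let $h=cG^{-\frac a{a-1}}\le\frac12$ with $c$ small. Let $w$ be a periodic solution, smooth in $x$, of $w_t+\Ds w=b\cdot\n w+g$ with $|b|\le G$. Then, for $0<t-r\le h$,
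$$\|\n w(t)\|_\infty\le C\min\big\{\|\n w(r)\|_\infty,\ (t-r)^{-\frac1a}\omega(w(r),1)\big\}+C\|g\|_\infty.$$
\end{Lemma}

\begin{proof}
Call $m(t)$ the right hand side with $C=1$. By \eqref{ker}, $\int|\n p_\tau(z)|(1+|z|)dz\le C\tau^{-1/a}$ for $\tau\le1$. So the terms of Duhamel's formula that contain $w(r)$ and $g$ have gradient at most $Cm(t)$. Moreover $\int_r^t(t-\rho)^{-1/a}m(\rho)d\rho\le Ch^{1-1/a}m(t)$. Thus $M=\sup\|\n w(t)\|_\infty/m(t)$ satisfies $M\le C+CGh^{1-1/a}M$, and the last term is absorbed.
\end{proof}

\subsection{Derivatives with respect to the noise}
We use the Malliavin derivative $D$ on $\mathcal H=L^2((0,T)\times\T_L)$, see \cite{Nu}. Adding $g\in\mathcal H$ to $\xi$ adds $\phi*g$ to the source. By the maximum principle $u^n(t,x)$ is Lipschitz in $g$, with a deterministic constant. Its directional derivative solves \eqref{lin} with source $\phi*g$. By Lemma \ref{crude}, $u^n(t,x)$ has moments of all orders. Hence it belongs to every $\mathbb D^{1,q}$, and
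\begin{equation}\label{D}
D_{r,y}u^n(t,x)=1_{(n,t)}(r)\,Q^n_{t,r}\phi_y(x).
\end{equation}
This function and its derivatives in $y$ are bounded. The Clark--Ocone formula and Burkholder's inequality give, for $q\ge2$,
\begin{align}
\|F-\E F\|_q^2&\le C_q\iint\|D_{r,y}F\|_q^2\,dy\,dr,\label{poin}\\
|\operatorname{Cov}(F,F')|&\le\iint\|D_{r,y}F\|_2\|D_{r,y}F'\|_2\,dy\,dr.\label{cov}
\end{align}

\section{Gradient regularity and existence of the solution for $\frac12<s<1$}\label{s3}

In the next two lemmas $u=u^n$. The first is a version of the integration by parts of \cite{GQ}. It uses only translation invariance.

\begin{Lemma}\label{ibp}
If $F\in\mathbb D^{1,2}$, then
$$\p_{x_j}\E[F\,u(t,x)]=-\E\langle DF,\p_{y_j}Du(t,x)\rangle_{\mathcal H}.$$
\end{Lemma}

\begin{proof}
Let $f_m$ and $g_m$ be the symmetric Wiener chaos kernels of $F$ and $u(t,0)$. The kernels $g^x_m$ of $u(t,x)$ are obtained from $g_m$ by replacing each space variable $y$ by $y-x$. Let $\p$ be the derivative in the $j$-th coordinate of the first space variable. By \eqref{D},
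$$\sum_mm\,m!\,\|\p g_m\|^2=\E\|\p_{y_j}Du(t,0)\|_{\mathcal H}^2<\infty.$$
Also $\sum m\,m!\|f_m\|^2<\infty$. So the series $\E[Fu(t,x)]=\sum m!\langle f_m,g^x_m\rangle$ can be differentiated term by term. By symmetry its derivative is $-\sum m\,m!\langle f_m,\p g_m^x\rangle$, which is the claimed expression.
\end{proof}

The second lemma is the key estimate. Its left hand side is an integral over the whole interval $(n,t)$, but the bound does not grow with the length of the interval.

\begin{Lemma}\label{anti}
For all $t,x,x'$ and $j$,
$$|\langle\p_{y_j}Du(t,x),Du(t,x')\rangle_{\mathcal H}|\le CG.$$
\end{Lemma}

\begin{proof}
Let $\pi_r,\pi_r'$ be the probability measures $Q^n_{t,r}(x,\cdot)$ and $Q^n_{t,r}(x',\cdot)$ on $\T_L$. Put
$$A_r=\pi_r\otimes\pi_r'-\pi_r'\otimes\pi_r,\qquad k(z)=-\p_{z_j}\int\phi(z+y)\phi(y)\,dy.$$
The function $k$ is odd and supported in $B_2$. By \eqref{D}, the scalar product equals
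$$\int_n^t\iint k(z-z')\,\pi_r(dz)\pi'_r(dz')\,dr=\frac12\int_n^t\iint k(z-z')\,A_r(dz,dz')\,dr.$$
Hence it suffices to prove that
\begin{equation}\label{near}
\int_n^t|A_r|(\mathcal N)\,dr\le CG,\qquad\text{where }\mathcal N=\{|z-z'|\le2\}.
\end{equation}

Write $S=S'+S''$ with independent terms, where $S''$ is a compound Poisson process with L\'evy density $c_01_{B_5}$. Let $\theta$ be the first jump time of $S''$. Fix $h_0\le1$ such that $\bP(|S'_\tau|\le1)\ge\frac12$ for $\tau\le h_0$, and let $h=h_0/G$. For $r\ge n+h$ put $q_z=Q^n_{r,r-h}(z,\cdot)$.

Let $(z,z')\in\mathcal N$ and start $X$ from $(r,z)$ or from $(r,z')$. We have $|Y_\tau|\le1$ for $\tau\le h$. Therefore, given $\theta=\tau<h$, the point $X_{\theta-}$ is within distance $4$ of $z$ with probability at least $\frac12$. So for both starting points the law of $(\theta,X_\theta)$ dominates $c\,d\tau\,dy$ on $(0,h)\times B_1(z)$. By the strong Markov property, $q_z$ and $q_{z'}$ both dominate the measure
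$$m=c\int_0^h\int_{B_1(z)}Q^n_{r-\tau,r-h}(y,\cdot)\,dy\,d\tau,$$
whose mass is $c_1h$. Thus $q_z\otimes q_{z'}$ and $q_{z'}\otimes q_z$ both dominate $m\otimes m$.

By the Markov property and the antisymmetry of $A_r$,
$$A_{r-h}=\iint\tfrac12\big(q_z\otimes q_{z'}-q_{z'}\otimes q_z\big)\,A_r(dz,dz').$$
The total variation of the integrand is at most $1$ everywhere, and at most $1-c_1^2h^2$ on $\mathcal N$. Consequently
$$c_1^2h^2|A_r|(\mathcal N)\le\|A_r\|_{TV}-\|A_{r-h}\|_{TV}.$$
Since $\|A_r\|_{TV}\le2$, the integral of the right hand side over $(n+h,t)$ is at most $2h$. The interval $(n,n+h)$ contributes at most $2h$ to \eqref{near}. This proves \eqref{near}.
\end{proof}

\begin{Proposition}\label{half}
We have $G\prec1$, $\ \sup_{n,t}\|\n^2u^n(t)\|_\infty\prec1$, and
$$\Lambda:=\sup_{n,\,t,\,x\ne x'}\frac{|u^n(t,x)-u^n(t,x')|}{|x-x'|^{1/2}}\prec1.$$
\end{Proposition}

\begin{proof}
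Let $Z=u^n(t,x)-u^n(t,x')$ and let $q$ be an even integer. We apply Lemma \ref{ibp} with $F=Z^{q-1}$ and integrate along the segment from $x'$ to $x$. By Lemma \ref{anti},
$$\E Z^q\le Cq|x-x'|\,\E[Z^{q-2}G].$$
H\"older's inequality then gives
\begin{equation}\label{incr}
\|u^n(t,x)-u^n(t,x')\|_q^2\le Cq\,|x-x'|\,\|G\|_q.
\end{equation}
By \eqref{semi},
$$\pm\p_ju^n(t,x)\le u^n(t,x\pm e_j)-u^n(t,x)+C(K+\sqrt{KG}).$$
After absorbing $\sqrt{KG}$, we get
$$G\le CK+C\sup_{n,j,t,x}|u^n(t,x+e_j)-u^n(t,x)|.$$
By \eqref{time} and the bound $G\le CL^2K$, restricting $(t,x)$ to a grid of mesh $L^{-12}$ changes the supremum by at most $CK^2$. There remain at most $L^{C_0}$ terms, with $C_0=C_0(N)$. So \eqref{incr} yields
$$\|G\|_q\le C\|K^2\|_q+C_qL^{C_0/q}\|G\|_q^{1/2}.$$
As $\|G\|_q$ is finite and $q$ is arbitrarily large, $G\prec1$.

It follows from \eqref{time} that the largest oscillation of the $u^n$ on a unit cube of space--time is $\prec1$. To bound $\Lambda$ we use $G$ when $|x-x'|\le1$, and \eqref{incr} at the integer points otherwise. The bound on $\n^2u^n$ follows from Lemma \ref{small} applied to $\p_jv$, with $v$ as in \eqref{v}.
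\end{proof}

We can now construct the solution in $\R^N$. Let $u_L$ denote the function $u^0$ on $\T_L$.

\begin{Proposition}\label{whole}
Problem \eqref{P} has a unique solution $u$. Moreover
\begin{equation}\label{approx}
\|u(t,x)-u_L(t,x)\|_q\le C_qL^{-1/2}\quad\text{for }t\le T_L,\ |x|\le L/4.
\end{equation}
\end{Proposition}

\begin{proof}
The sources of $u_L$ and $u_{2L}$ coincide with $f$ in $B_{3L/8}$. By \eqref{time}, the suprema of $|u_L|$ and $|u_{2L}|$ up to time $T$ are $\prec T$. Start the process associated with either of them in $\overline{B_{L/4}}$. It leaves $B_{3L/8}$ before time $T$ with probability at most $CTL^{-a}+1_{\{TG\ge L/16\}}\prec TL^{-a}$. We use \eqref{comp} in both directions and obtain
$$\sup_{t\le T,\,|x|\le L/4}|u_L-u_{2L}|\prec T^2L^{-a}\le L^{\frac12-a}.$$
Since $a>1$, the sequence $u_L$ converges and its limit $u$ satisfies \eqref{approx}.

We interpolate with the bound on the second derivatives and use the Borel--Cantelli lemma. For each $\beta<1$, almost surely, for all large $L$ and $t\le T_L$,
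$$\|u_L(t)-u_{2L}(t)\|_{C^{1,\beta}(B_{L/4})}\le L^{-c},\qquad\|u_L(t)\|_{C^1}\le L^{1/2}.$$
Hence, on bounded time intervals, $u_L\to u$ in $C^{1,\beta}_{loc}$ and $(|u_L|+|\n u_L|)(1+|x|)^{-1/2}$ is bounded uniformly in $L$. Taking $\beta>a-1$, we can pass to the limit in the equation.
\end{proof}

\section{Estimates for the drift term. Proof of Theorem \ref{apriori}}\label{s4}

We return to the torus. For $\tau\ge1$ and $m\ge2$, define
$$\Delta_m(\tau)=\sup_{n,t,x}\Big(\bE^n_{t,x}\sup_{\rho\le\tau\wedge(t-n)}|Y_\rho|^m\Big)^{\frac1m},\qquad F(\tau)=\sup_{t\le\tau\wedge T,\ x}|u^0(t,x)-\E u^0(t,x)|.$$
Notice that $\E u^0(t,x)$ does not depend on $x$.

\begin{Proposition}\label{drift}
Let $\gamma_*=\max\{\frac1a,\frac23\}$ and $\zeta=\frac12+\frac{\gamma_*}4$. Then $F(\tau)\prec\tau^{\gamma_*/2}$, and $\sup_{\tau\ge1}\tau^{-\zeta}\Delta_m(\tau)\prec1$ for each $m$.
\end{Proposition}

\begin{proof}
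It is enough to consider $\tau\le T$. For $\beta\le1$, let $(H_\beta)$ be the statement
$$\sup_{\tau\ge1}\tau^{-\beta}\Delta_m(\tau)\prec1\quad\text{for each }m.$$
Since $\Delta_m(\tau)\le G\tau$, $(H_1)$ holds. Assume $(H_\beta)$ and put $\gamma=\max\{\beta,\frac1a\}$. Then
\begin{equation}\label{range}
\sup_{n,t,x}\bE^n_{t,x}\sup_{\rho\le\tau\wedge(t-n)}|X_\rho-x|\prec\tau^\gamma.
\end{equation}
We will deduce $(H_{\beta'})$ with $\beta'=\frac12+\frac\gamma4$.

\smallskip
{\bf First step:} $F(\tau)\prec\tau^{\gamma/2}$.

Suppose that $F(\tau)\prec\Phi$ for some deterministic $\Phi$. By \eqref{time} this is true for $\Phi=\tau$. Fix $\delta\in(0,\frac14)$ and let $R=L^\delta\tau^\gamma\le L^{1/2}$. Given $x$, choose $x'$ at distance $2R+3$ from $x$. Let $\xi''$ be an independent copy of $\xi$. Let $\xi'$ be the white noise equal to $\xi$ in $B_{R+1}(x)$ and to $\xi''$ elsewhere. Call $u'$ and $u''$ the corresponding versions of $u^0$.

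The three solutions have the same law, and so the same mean. Therefore the suprema of their differences up to time $\tau$ are $\prec\Phi$. The sources of $u^0$ and $u'$ agree in $B_R(x)$. By \eqref{range}, the probability of leaving this ball from $x$ before time $\tau$ is $\prec L^{-\delta}$. Using \eqref{comp} in both directions we get, for $t\le\tau$,
$$u^0(t,x)-u'(t,x)\prec L^{-\delta}\Phi.$$
In the same way $u'(t,x')-u''(t,x')\prec L^{-\delta}\Phi$. By Proposition \ref{half}, $u'(t,x)-u'(t,x')\prec R^{1/2}$. We add the three bounds and average over $\xi''$. By Jensen's inequality,
$$u^0(t,x)-\E u^0(t,x)\prec R^{1/2}+L^{-\delta}\Phi.$$
Taking the maximum over the integer points, and recalling that the oscillation on unit cubes is $\prec1$, we find $F(\tau)\prec R^{1/2}+L^{-\delta}\Phi$. After $\lceil1/\delta\rceil$ repetitions this becomes $F(\tau)\prec L^{\delta/2}\tau^{\gamma/2}$. The claim follows because $\delta$ is arbitrary.

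\smallskip
{\bf Second step:} for integers $n\le r<t\le T$ and $\tau=t-r$,
\begin{equation}\label{mean}
\sup_x|\bE^n_{t,x}Y_\tau|\prec\tau^{\beta'}.
\end{equation}

Fix $\eta\in\R^N$. Let $\hat u$ be the solution which vanishes at time $r$ and has source $\hat f(t',x)=f(t',x-(t'-r)\eta)$. A shear preserves the law of the white noise. So $\hat u(t)$, like $u^r(t)$, has the law of $u^0(\tau)$. The function
$$u'(t',x)=\eta\cdot x+\tfrac12|\eta|^2(t'-r)+\hat u\big(t',x+(t'-r)\eta\big)$$
solves the equation with source $f$, and $u'(r,x)=\eta\cdot x$. This is a direct computation when $W$ is smooth in time, and the general case follows by continuity in $W$.

We apply \eqref{comp} to the pairs $(u^n,u')$ and $(u^r,u^n)$:
\begin{align*}
(u^n-u')(t,x)&\le\bE^n_{t,x}u^n(r,X_\tau)-\eta\cdot(x+\bE^n_{t,x}Y_\tau),\\
(u^r-u^n)(t,x)&\le-\bE^r_{t,x}u^n(r,X_\tau).
\end{align*}
Their sum reads
\begin{align*}
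\eta\cdot\bE^n_{t,x}Y_\tau\le\tfrac12|\eta|^2\tau&+\big[\hat u(t,x+\tau\eta)-u^r(t,x)\big]\\
&+\big[\bE^n_{t,x}u^n(r,X_\tau)-\bE^r_{t,x}u^n(r,X_\tau)\big].
\end{align*}
The supremum in $x$ of the absolute value of each bracket is $\prec\tau^{\gamma/2}$. For the first bracket this is the first step. For the second it follows from $\Lambda\prec1$ and \eqref{range}. The choices $\eta=\pm\tau^{\frac\gamma4-\frac12}e_j$ give \eqref{mean}.

\smallskip
{\bf Third step:} $(H_{\beta'})$ holds.

Let $\mu$ be the supremum of $\tau^{-\beta'}|\bE^n_{t,x}Y_\tau|$ over all the parameters in \eqref{mean}. Then $\mu\prec1$. Let $M\ge2$ and $\tau\ge1$ be integers. Divide a time interval of length at most $M\tau$ into an initial piece of length less than one, at most $M$ blocks of length $\tau$ with integer endpoints, and a last piece of length less than $\tau$.

By the Markov property, the increment of $Y$ over a block has conditional mean at most $\mu\tau^{\beta'}$. After subtracting these means we have martingale differences whose norms in $L^m(\bP)$ are at most $2\Delta_m(\tau)$. The largest oscillation of $Y$ within one piece has norm at most $2(M+2)^{1/m}\Delta_m(\tau)$. The inequalities of Doob and Burkholder give
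$$\Delta_m(M\tau)\le C_m\sqrt M\,\Delta_m(\tau)+M\mu\tau^{\beta'}.$$
Since $\beta'>\frac12$, we can fix $M$ with $C_m\sqrt M\le\frac12M^{\beta'}$. Then $d_k=M^{-k\beta'}\Delta_m(M^k)$ satisfies $d_0\le G$ and $d_{k+1}\le\frac12d_k+M\mu$. Hence $\sup_kd_k\prec1$. This gives $(H_{\beta'})$, because $\Delta_m$ is nondecreasing.

\smallskip
The map $\beta\mapsto\frac12+\frac14\max\{\beta,\frac1a\}$ is a contraction whose fixed point is $\zeta$. So $(H_\beta)$ holds for all $\beta>\zeta$. It holds for $\beta=\zeta$ as well, since $\tau\le L$. Finally $\max\{\zeta,\frac1a\}=\gamma_*$, and the first step gives the bound on $F$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{apriori}]
By translation invariance we may take $x=0$. Choose $L\le Ct^4$ with $T_L\ge t$. The second estimate follows from Proposition \ref{drift} and \eqref{approx}. If $1\le|x'|\le t$, the first follows from Proposition \ref{half} and \eqref{approx}. If $|x'|>t$, it follows from the second.
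\end{proof}

\section{Large scale regularity for the linear problem with $\frac12<s<\frac34$}\label{s5}

From now on $a<\frac32$. This hypothesis enters only through the inequality
$$\kappa_0:=\frac1a-\zeta=\frac{3-2a}{4a}>0.$$
The letter $\cC$ denotes a random variable with $1\le\cC\prec1$. It may change from line to line, but it does not depend on the points, times, scales and functions in the estimate.

\begin{Lemma}\label{heat}
For $1\le\ell\le T$, $n\le r\le t\le T$ and every finite measure $g$ on $\T_L$,
\begin{equation}\label{star}
|Q^n_{t,r}P_\ell g-P_{\ell+t-r}g|\le\cC\ell^{-\kappa_0}P_{\ell+t-r}|g|.
\end{equation}
In particular,
\begin{equation}\label{upper}
|Q^n_{t,r}\phi_y|\le\cC\,p_{1+t-r}(\cdot-y).
\end{equation}
\end{Lemma}

\begin{proof}
By superposition we may take $g=\delta_y$. The bounds will be uniform in $y$, so we write them for $y=0$. Fix a small $\e>0$ and $m\ge(N+4)/\e$. Consider the event on which $\Delta_m(\tau)\le L^\e\tau^\zeta$ for all $\tau\ge1$. Its complement has probability $O(L^{-A})$ for every $A$. On the complement we can take $\cC=CL^{N+3}$, because $cL^{-N-2}\le p_\ell\le C$ for $1\le\ell\le4T$. So we work on this event.

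Let $\ell_*=L^{2\e/\kappa_0}$. Suppose first that $\ell_*\le\ell\le2T$ and $\tau:=t-r\le\ell$. Outside a set of $\bP$-probability $L^{-N-4}$ we have $|Y_\tau|\le L^{2\e}\ell^\zeta\le\ell^{1/a}$. By \eqref{shift} and the lower bound on the kernel,
\begin{align*}
|Q^n_{t,r}p_\ell(x)-p_{\ell+\tau}(x)|&\le\bE^n_{t,x}|p_\ell(x+S_\tau+Y_\tau)-p_\ell(x+S_\tau)|\\
&\le CL^{2\e}\ell^{-\kappa_0}p_{\ell+\tau}(x).
\end{align*}
For general $\tau$ we apply this on consecutive intervals of lengths $\ell,2\ell,4\ell,\dots$, the last of which may be incomplete. Since $Q^n$ preserves positivity, the total relative error is at most
$$\prod_{k\ge0}\big(1+CL^{2\e}(2^k\ell)^{-\kappa_0}\big)-1\le CL^{2\e}\ell^{-\kappa_0}.$$
If $1\le\ell<\ell_*$, then $p_\ell\le C\ell_*^Np_{\ell_*}$ and $p_{\ell_*+\tau}\le C\ell_*p_{\ell+\tau}$. Therefore $Q^n_{t,r}p_\ell\le C\ell_*^{N+1}p_{\ell+\tau}$.

In all cases \eqref{star} holds with the constant $C\ell_*^{N+2}$, and $\e$ is arbitrary. Estimate \eqref{upper} follows because $|\phi|\le Cp_1$.
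\end{proof}

The next result is the large scale Lipschitz estimate.

\begin{Lemma}\label{lip}
Let $\tau=t-r\ge1$ and $n,n'\le r$. Let $w$ be either a periodic solution of \eqref{lin} on $[r,t]$, smooth in $x$, or the difference $u^n-u^{n'}$. Then
$$\|\n w(t)\|_\infty\le\cC\,\tau^{-\frac1a}\sup_{r\le t'\le t}\omega\big(w(t'),\tau^{\frac1a}\big).$$
\end{Lemma}

\begin{proof}
In the first case put $n'=n$. For an interval $I$ write $\Omega_I(R)=\sup_{t'\in I}\omega(w(t'),R)$. Fix $\e>0$. Let $R\ge1$, $h=L^\e R^a$ and $I=[t'-h,t']\subset[r,t]$.

Let $k$ be a smooth probability density supported in $B_1$, and let $k_R=R^{-N}k(\cdot/R)$. The L\'evy density of $S$ dominates $c_0R^{-a}k_R$. We split off the corresponding compound Poisson process and call $\theta$ its first jump time. Let $X$ start from $(t',x)$ with drift $\n u^n$, and let $X'$ start from $(t',x')$ with drift $\n u^{n'}$. Both are driven by the same $S$, so $X-X'=x-x'+Y-Y'$. With $\bar\theta=\theta\wedge h$, Dynkin's formula or \eqref{comp} gives
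$$w(t',x)-w(t',x')\le\bE\big[w(t'-\bar\theta,X_{\bar\theta})-w(t'-\bar\theta,X'_{\bar\theta})\big].$$

The jump at time $\theta$ has density $k_R$ and is independent of $(\theta,X_{\theta-},X'_{\theta-})$. On $\{\theta\le h\}$ we integrate over it first. This replaces $w$ by an average whose Lipschitz constant is at most $C\Omega_I(R)/R$. The event $\{\theta>h\}$ has probability $e^{-c_0L^\e}$, and there we use $\omega(w,d)\le(1+d/R)\,\omega(w,R)$. Thus, for $\rho\le R$,
$$\omega(w(t'),\rho)\le C\,\frac{\Omega_I(R)}R\Big(\rho+\Delta_2(h)+e^{-c_0L^\e}(R+Gh)\Big).$$
By Proposition \ref{drift}, $\Delta_2(h)\le\cC L^\e R^{a\zeta}$. Recall that $a\zeta<1$ and $R\le h\le L$. We conclude that
\begin{equation}\label{step}
\frac{\omega(w(t'),R^{a\zeta})}{R^{a\zeta}}\le\cC L^\e\,\frac{\Omega_I(R)}R.
\end{equation}

Fix an integer $J\ge1$. Let $R_0=(\tau/(2JL^\e))^{1/a}$ and $R_{i+1}=R_i^{a\zeta}$. If $R_0\ge1$, we apply \eqref{step} with $R_0,\dots,R_{J-1}$. This uses a total time of at most $\tau/2$, and $1\le R_J\le L^{(a\zeta)^J}$. Hence, for $t-\frac\tau2\le t'\le t$,
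$$\omega(w(t'),1)\le L^{(a\zeta)^J}(\cC L^\e)^J\,2JL^\e\,\tau^{-\frac1a}\,\Omega_{[r,t]}(\tau^{\frac1a}).$$
If $R_0<1$ this inequality is trivial. Choosing first $J$ large and then $\e$ small, we see that the best constant in front of $\tau^{-1/a}\Omega_{[r,t]}(\tau^{1/a})$ is $\prec1$. To finish we apply Lemma \ref{small} with $b=\frac12(\n u^n+\n u^{n'})$ and $g=0$.
\end{proof}

We record two consequences. Apply Lemma \ref{lip} to $Q^n_{\cdot,r}\phi_y$ on $[\frac{r+t}2,t]$ and use \eqref{upper}; if $t-r\le2$, use Lemma \ref{small} instead. This gives
\begin{equation}\label{gradQ}
\|\n Q^n_{t,r}\phi_y\|_\infty\le\cC(1+t-r)^{-\frac{N+1}a}.
\end{equation}
Applying it to $u^0-u^n$ on $[n,t]$, and using $\Lambda\prec1$, we see that the slope forgets the remote past:
\begin{equation}\label{forget}
\|\n u^0(t)-\n u^n(t)\|_\infty\le\cC(t-n)^{-\frac1{2a}}\qquad\text{for }t\ge n+1.
\end{equation}

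We can now show that the effect of the noise at time $r$ depends on the nonlinearity only through times close to $r$, up to a small error.

\begin{Proposition}\label{local}
There is $\kappa\in(0,\frac12)$ such that, for $n\le r\le t'\le t\le T$ and $d=\min\{r-n,\,t'-r\}$,
$$|Q^0_{t,r}\phi_y-P_{t-t'}Q^n_{t',r}\phi_y|\le\cC(1+d)^{-\kappa}\,p_{1+t-r}(\cdot-y).$$
\end{Proposition}

\begin{proof}
We write the proof for $y=0$. Put $\ell=d^{\frac1{2N+1}}$. By \eqref{upper} we may assume that $\ell\ge2$. Let $M=\ell^{\frac1{4N}}$. By \eqref{ker},
\begin{equation}\label{tail}
p_\ell(z)\le CM^{-1}p_{M\ell}(z)\quad\text{if }|z|\ge(M\ell)^{1/a},
\end{equation}
while $p_{M\ell}(z)\ge c(M\ell)^{-N/a}$ for the other $z$. Consequently
\begin{equation}\label{min}
\min\big\{p_\ell,\ \ell^{-\frac{2N+1}{2a}}\big\}\le C\ell^{-c}p_{M\ell}.
\end{equation}
For $i\in\{0,n\}$ put $g^i=Q^i_{r+\ell,r}\phi$ and $\Psi^i=\int g^i$. By \eqref{upper}, $|g^i|\le\cC p_\ell$ and $|\Psi^i|\le\cC$.

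\smallskip
{\bf First step:} for $\ell^2\le\tau\le T-r$,
\begin{equation}\label{llt}
|Q^i_{r+\tau,r}\phi-\Psi^ip_\tau|\le\cC\ell^{-c}p_\tau.
\end{equation}
Let $\ell'=\sqrt\ell$. By \eqref{gradQ}, $|g^i-P_{\ell'}g^i|\le\cC\ell^{-\frac{2N+1}{2a}}$. This difference is also bounded by $\cC p_\ell$. By \eqref{min} it is at most $\cC\ell^{-c}p_{M\ell}$. Notice that $M\ell\le\ell^{-3/4}\tau$. We apply $Q^i_{r+\tau,r+\ell}$ and use Lemma \ref{heat} twice, for $p_{M\ell}$ and for $P_{\ell'}g^i$. With $\tau'=\tau-\ell+\ell'\in[\frac\tau2,\tau]$, we obtain
$$|Q^i_{r+\tau,r}\phi-P_{\tau'}g^i|\le\cC\ell^{-c}p_\tau.$$
Next,
$$P_{\tau'}g^i(x)-\Psi^ip_{\tau'}(x)=\int g^i(z)\big(p_{\tau'}(x-z)-p_{\tau'}(x)\big)dz.$$
By \eqref{shift}, the region $|z|\le(M\ell)^{1/a}$ contributes at most $\cC(M\ell/\tau)^{1/a}p_\tau(x)$. By \eqref{tail}, the rest contributes at most $\cC M^{-1}p_\tau(x)$. Finally $|p_{\tau'}-p_\tau|\le C\ell\tau^{-1}p_\tau$. This proves \eqref{llt}.

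\smallskip
{\bf Second step:} $|\Psi^0-\Psi^n|\le\cC\ell^{-c}$.

By Duhamel's formula, \eqref{gradQ} and \eqref{forget},
$$\|g^0-g^n\|_\infty\le\int_r^{r+\ell}\|\n(u^0-u^n)(\rho)\|_\infty\|\n Q^n_{\rho,r}\phi\|_\infty\,d\rho\le\cC d^{-\frac1{2a}}=\cC\ell^{-\frac{2N+1}{2a}}.$$
Here we used that $N+1>a$. Also $|g^0-g^n|\le\cC p_\ell$. The claim follows by integrating \eqref{min}.

\smallskip
To conclude we use \eqref{llt} with $(i,\tau)=(0,t-r)$ and with $(i,\tau)=(n,t'-r)$, and apply $P_{t-t'}$ to the second inequality.
\end{proof}

\section{The scaling limit. Proofs of Theorem \ref{main} and Theorem \ref{height}}\label{s6}

\begin{proof}[\bf Proof of Theorem \ref{main} and of Theorem \ref{height} (I)]
Fix $t_1,\dots,t_I>0$ and measures $\mu_1,\dots,\mu_I$. Each $\mu_i$ has a density in $C_c^\infty(\R^N)$ or, if $N=1$, may be a multiple of a Dirac mass. Constants may now depend on these data. Put
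$$\cX_R=\sum_i\langle U_R(t_i),\mu_i\rangle,\qquad V=\int_0^\infty\Big\|\sum_i1_{\{r<t_i\}}P_{t_i-r}\mu_i\Big\|^2_{L^2(\R^N)}dr.$$
The corresponding variable for \eqref{EW} is centered Gaussian with variance $\sigma^2V$. By the Cram\'er--Wold theorem and polarization, it suffices to show that $\cX_R$ converges to this law and that $\E\cX_R^2=\sigma^2V+O(R^{-c})$.

Let $\Theta=R^a$. Choose an integer $j$ with $4^j\le\Theta\le4^{j+1}$, and put
$$\tau=2^j,\qquad L=\tau^{4(N+3)}.$$
For large $R$ all the times $\Theta t_i$ are less than $T$. Since $L$ is a fixed power of $\tau$, any factor $L^\e$ can be absorbed into a factor $\tau^{-c}$ by decreasing $c$.

Let $\nu_i$ be $R^{(N-a)/2}$ times the image of $\mu_i$ under $x\mapsto Rx$. We regard it as a measure on $\T_L$. By \eqref{approx}, the variable
$$\cX=\sum_i\langle u^0(\Theta t_i)-\E u^0(\Theta t_i),\nu_i\rangle$$
satisfies $\|\cX_R-\cX\|_2\le CR^{N/2}L^{-1/2}\le C\tau^{-1}$. For both kinds of measures, \eqref{ker} and scaling give
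\begin{equation}\label{e}
\|P_r|\nu_i|\|^2_{L^2}\le Ce(r),\qquad e(r):=\Theta^{\frac1a-1}r^{-\frac1a},\qquad0<r\le C\Theta.
\end{equation}
Notice that $\int_0^{C\Theta}e\le C$, and that $\int_0^{2\tau}e\le C\tau e(\tau)\le C\tau^{-c}$.

\smallskip
{\bf First step: approximation by independent fields.} Define
$$Z_k=u^{(k-1)\tau}(k\tau)-\E u^{(k-1)\tau}(k\tau),\qquad\psi_k=\sum_i1_{\{k\tau\le\Theta t_i-\tau\}}P_{\Theta t_i-k\tau}\nu_i,$$
and $\tilde\cX=\sum_{k\ge1}\langle Z_k,\psi_k\rangle$. The fields $Z_k$ are independent and identically distributed. We claim that
\begin{equation}\label{indep}
\|\cX-\tilde\cX\|_2\le C\tau^{-c}.
\end{equation}
By linearity we may consider a single time $t=\Theta t_i$ and measure $\nu=\nu_i$. Let $(k-1)\tau<r<k\tau$ with $k\tau\le t-\tau$. By \eqref{D} and Proposition \ref{local},
$$|D_{r,y}(\cX-\tilde\cX)|\le\cC\big(1+\operatorname{dist}(r,\tau\mathbb Z)\big)^{-\kappa}P_{1+t-r}|\nu|(y).$$
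On such a block $e(1+t-r)$ varies by a bounded factor, and the average of $(1+\operatorname{dist}(r,\tau\mathbb Z))^{-2\kappa}$ is at most $C\tau^{-2\kappa}$. The remaining $r<t$ lie in $(t-2\tau,t)$. There \eqref{upper} bounds the derivative by $\cC P_{1+t-r}|\nu|(y)$. By \eqref{poin} and \eqref{e},
$$\|\cX-\tilde\cX\|_2^2\le CL^\e\Big(\tau^{-2\kappa}\int_0^{C\Theta}e+\int_0^{2\tau}e\Big),$$
which gives \eqref{indep}.

\smallskip
{\bf Second step: the variance.} Put
$$\Gamma(x)=\E[Z_1(x)Z_1(0)],\qquad\sigma_j^2=\frac1\tau\int_{\T_L}\Gamma.$$
The number $\sigma_j^2$ does not depend on the $t_i$ and $\mu_i$. By \eqref{cov} and \eqref{upper}, $|\Gamma|\le CL^\e\int_0^\tau p_{2+2r}\,dr$. Hence $\sigma_j^2\le CL^\e$ and $\int|x||\Gamma(x)|dx\le CL^\e\tau^{1+1/a}$. It follows that
$$\big|\E\langle Z_k,\psi_k\rangle^2-\tau\sigma_j^2\|\psi_k\|_{L^2}^2\big|\le CL^\e\tau^{1+\frac1a}\|\psi_k\|_{L^2}\|\n\psi_k\|_{L^2}.$$
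Let $\rho_k$ be the least of the numbers $\Theta t_i-k\tau$ which are at least $\tau$. By \eqref{ker} and \eqref{e},
$$\|\psi_k\|^2_{L^2}\le Ce(\rho_k),\qquad\|\n\psi_k\|^2_{L^2}\le C\rho_k^{-2/a}e(\rho_k).$$
So the sum of the errors over $k$ is at most $CL^\e\tau e(\tau)\sum_{m\ge1}m^{-2/a}\le C\tau^{-c}$.

We also have
\begin{equation}\label{riem}
\tau\sum_k\|\psi_k\|_{L^2}^2=V+O(\tau^{-c}).
\end{equation}
Indeed, expand the square and consider a pair with $t=\Theta t_i\le t'=\Theta t_{i'}$. It contributes a Riemann sum for the function $r\mapsto\iint p_{t+t'-2r}(x-x')\nu_i(dx)\nu_{i'}(dx')$ on $(0,t)$. This function is bounded by $Ce(t-r)$, and its derivative by $Ce(t-r)/(t-r)$. Thus the sum differs from the integral by at most $C\tau e(\tau)$. Replacing the periodic kernel by the kernel of $\R^N$ costs at most $C\Theta^2R^NL^{-N-a}\le C\tau^{-1}$. After rescaling, the resulting integrals add up to $V$.

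Combining these estimates with \eqref{indep}, we reach
\begin{equation}\label{var}
|\E\tilde\cX^2-\sigma_j^2V|+|\E\cX_R^2-\sigma_j^2V|\le C2^{-cj}\qquad\text{if }4^j\le R^a\le4^{j+1}.
\end{equation}
Fix one choice of data with $V>0$, and take $R^a=4^{j+1}$. Then \eqref{var} applies with both $j$ and $j+1$, and $\cX_R$ is the same in the two cases. Therefore $|\sigma_{j+1}^2-\sigma_j^2|\le C2^{-cj}$. So there is $\sigma\in[0,\infty)$ with $\sigma_j^2=\sigma^2+O(2^{-cj})$. Going back to \eqref{var} with general data, we get $\E\cX_R^2=\sigma^2V+O(R^{-c})$.

\smallskip
{\bf Third step: the Gaussian limit.} By \eqref{poin} and \eqref{upper},
$$\|\langle Z_k,\psi_k\rangle\|_4^2\le CL^\e\int_0^\tau\|P_{1+r}|\psi_k|\|^2_{L^2}dr\le CL^\e\tau\|\psi_k\|_{L^2}^2.$$
Since $\|\psi_k\|^2_{L^2}\le Ce(\tau)$, it follows from \eqref{riem} that
$$\sum_k\E\langle Z_k,\psi_k\rangle^4\le CL^{2\e}\tau e(\tau)\longrightarrow0.$$
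By Lyapunov's central limit theorem, $\tilde\cX$ converges in law to a centered Gaussian variable with variance $\sigma^2V$. By \eqref{indep}, so does $\cX_R$.

\smallskip
{\bf Fourth step: the lower bound on $\sigma$.} Let $F=\int_{\T_L}Z_1$, so that $\E F^2=\tau L^N\sigma_j^2$. For $0<r<\tau$, \eqref{D} gives $\int D_{r,y}F\,dy=L^N\int\phi$. By translation invariance $\E D_{r,y}F$ does not depend on $y$, so it equals $\int\phi$. This is the kernel of the projection of $F$ on the first chaos. Hence $\E F^2\ge\tau L^N(\int\phi)^2$, and $\sigma\ge|\int\phi|$.

\smallskip
Finally let $N=1$, $I=1$, $t_1=1$ and $\mu_1=\delta_0$. Then
$$V=\int_0^1p_{2r}(0)\,dr=\frac{\Gamma(1/a)}{2^{1/a}\pi(a-1)},$$
where $\Gamma$ is now Euler's function. This is the constant in Theorem \ref{height} (I).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{height} (II)]
Let $N\ge2$, $q\ge2$ and $m(t)=\|u(t,0)-\E u(t,0)\|_q$. By \eqref{time} and \eqref{approx}, $m$ is bounded on $[0,4]$. For $t\ge4$ put $n=\lfloor t/2\rfloor$ and $\ell=t^{1/4}$, and choose $L\le Ct^4$ with $T_L\ge t$. Let $w=u^0(t)-u^n(t)$. By \eqref{forget},
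$$|w-P_\ell w|\le\cC\ell^{\frac1a}t^{-\frac1{2a}}=\cC t^{-\frac1{4a}}.$$
By \eqref{upper}, $|D_{r,y}P_\ell w(0)|\le\cC p_{1+\ell+t-r}(y)$. Since $N>a$, \eqref{poin} gives
$$\|P_\ell w(0)-\E P_\ell w(0)\|_q^2\le CL^\e\int_\ell^\infty r^{-\frac Na}dr\le Ct^{-c}.$$
Thus $\|w(0)-\E w(0)\|_q\le Ct^{-c}$. The field $u^n(t)$ has the law of $u^0(t-n)$. Using \eqref{approx} we obtain
$$m(t)\le m(t-n)+Ct^{-c}.$$
As $t-n\le\frac34t$, iteration shows that $m$ is bounded.
\end{proof}

\subsection{Some remarks on the range $s\ge\frac34$}
At $s=\frac34$ the exponent $\kappa_0$ vanishes and the argument of Section \ref{s5} stops. For $N=1$ and $s>\frac34$, the predictions of \cite{Ka} suggest that the bound $t^{1/3}$ of Theorem \ref{apriori} is attained, at least when $|\lambda|$ is large. Our method gives no matching lower bound, because with jumps the scalar product in Lemma \ref{anti} has no evident sign. For $N\ge2$ the roughness exponent is believed to be smaller than $\frac12$, so Theorem \ref{main} should remain true somewhat beyond $s=\frac34$. We leave both questions open.

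\end{document}
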